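\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\sG}{\mathsf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\bG}{\mathbf G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{Degenerate Liapunov center theorem}
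\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a normal form and equivariant cohomology, we extend the Liapunov center theorem to the eigenvalue zero. If a smooth Hamiltonian has a strict local minimum with degenerate Hessian, then periodic solutions with minimal periods tending to infinity accumulate at this minimum and oscillate along the kernel of the Hessian. Nothing is assumed about resonances or higher order terms. By the same method we prove that every smooth compact convex hypersurface in $\R^{2n}$ carries at least $n$ closed characteristics. This is Ekeland's conjecture in the smooth category. It was known for hypersurfaces of positive curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $z_0$ be a stationary solution of the Hamiltonian system
\begin{equation}\label{ham}
\dot z=J\nabla H(z),\qquad z\in\R^{2n}.
\end{equation}
Suppose that $\pm i\beta\ne0$ are simple eigenvalues of $J\nabla^2H(z_0)$ and that no other eigenvalue is an integer multiple of $i\beta$. The Liapunov center theorem then gives periodic solutions which shrink to $z_0$, are tangent to the corresponding eigenspace, and have minimal periods tending to $2\pi/\beta$. Newtonian systems $\ddot q=-\nabla U(q)$ are the case $H=\frac12|p|^2+U(q)$.

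Resonances were admitted by Weinstein \cite{We}, Moser \cite{Mo}, and Fadell and Rabinowitz \cite{FR}. In particular, every energy level close to a non-degenerate minimum carries at least $n$ periodic orbits. Szulkin \cite{Sz} and Dancer and Rybicki \cite{DR} allowed the stationary solution to be degenerate. P\'erez-Chavela, Rybicki and Strzelecki \cite{PRS} replaced it by a non-degenerate orbit of a compact Lie group, and degenerate orbits were treated in \cite{PRS2,St,GKRS}.

In all these theorems the periodic solutions come from a non-zero frequency and have bounded periods. This leaves two questions at a degenerate minimum. Does the frequency zero have periodic solutions of its own? Are there still $n$ periodic orbits on each level?

The difficulty is that zero is in resonance with every other frequency. The solutions we look for have long periods, and a variational method must distinguish them from multiple covers of the fast ones. If all frequencies vanish there are no fast solutions, and the almost existence theorem \cite{HZ} answers the first question. In the presence of fast directions, slow periodic orbits have been found by perturbation methods, under non-degeneracy assumptions or for one slow degree of freedom; see Malchiodi \cite{Mal} and Gelfreich and Lerman \cite{GL}.

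We answer the first question in general, and the second for convex Hamiltonians. Throughout, smooth means $C^\infty$.

\begin{Theorem}[Degenerate Liapunov center theorem]\label{main}
Let $H$ be smooth near $z_0\in\R^{2n}$, and assume that
\begin{enumerate}
\item $z_0$ is a strict local minimum of $H$,
\item $\det\nabla^2H(z_0)=0$.
\end{enumerate}
Then system \eqref{ham} has non-stationary periodic solutions $z_k$ which converge uniformly to $z_0$ and whose minimal periods tend to infinity. Moreover, if $\bar z_k$ is the mean value of $z_k$, then
\[
\|\nabla^2H(z_0)(z_k-\bar z_k)\|_{L^2}=o\big(\|z_k-\bar z_k\|_{L^2}\big).
\]
\end{Theorem}

The Hamiltonian may vanish to infinite order along the kernel, and $z_0$ need not be an isolated critical point.

For convex Hamiltonians the second question is part of Ekeland's conjecture \cite[p.~198]{Ek}, which predicts $n$ closed characteristics on every compact convex hypersurface in $\R^{2n}$. For hypersurfaces of positive curvature, Long and Zhu \cite{LZ} found $[n/2]+1$ of them. \c Cineli, Ginzburg and G\"urel \cite{CGG} obtained $n$ under dynamical convexity, which means that the lower Conley--Zehnder index of every closed characteristic is at least $n+1$. Positive curvature implies this condition \cite{HWZ}, but convexity alone does not. For example, the circle $z_2=0$ on $\{\pi|z_1|^2+|z_2|^4=1\}\subset\C^2$ has lower index $1$. The results which reach $n$ under weaker index conditions, such as \cite{FZ}, assume that all orbits are non-degenerate.

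\begin{Theorem}\label{ekeland}
If $\Sigma\subset\R^{2n}$ is the smooth boundary of a compact convex body, then $\Sigma$ carries at least $n$ geometrically distinct closed characteristics.
\end{Theorem}

The bound is attained by irrational ellipsoids. The new step in the proof is a counterpart of Theorem \ref{main} for periodic orbits. Generating functions are recalled in Section \ref{prelim}.

\begin{Definition}\label{pdm}
A prime closed characteristic with Poincar\'e map $\vp$ is a \emph{partially degenerate minimum} if for every $\eps>0$ some iterate $\vp^m$ has, in suitable symplectic coordinates, a generating function $G$ with a strict local minimum at $0$, with $\det\nabla^2G(0)=0$ and $\|\nabla^2G(0)\|\le\eps$.
\end{Definition}

\begin{Theorem}\label{sdm}
A smooth star-shaped hypersurface in $\R^{2n}$ which carries a partially degenerate minimum has infinitely many geometrically distinct closed characteristics.
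\end{Theorem}

When all Floquet multipliers equal $1$, these are, up to a sign convention, the symplectically degenerate maxima from the proofs of the Conley conjecture by Hingston \cite{Hi} and Ginzburg \cite{Gi}. In that case Theorem \ref{sdm} is due to Ginzburg, Hein, Hryniewicz and Macarini \cite{GHHM}. Here irrational rotations and roots of unity are allowed as well. We do not treat hypersurfaces of class $C^1$, which Ekeland's formulation includes, nor the multiplicity problem for general star-shaped hypersurfaces.

The article is arranged as follows. Section \ref{prelim} introduces a finite-dimensional action functional. In Section \ref{normal} we show that a degenerate minimum has a circle symmetry, up to an error bounded by a high power of the energy. The fixed space of this symmetry consists of the slow directions. Section \ref{linking} contains the main argument. A Borsuk--Ulam type estimate shows that resonances cannot destroy the linking in the slow directions for all periods at once. This gives a cohomology class which survives when the symmetry is broken. Theorem \ref{main} is proved in Section \ref{proofmain}, and Theorems \ref{sdm} and \ref{ekeland} in Section \ref{proofmult}. Section \ref{appl} gives consequences for Newtonian systems.

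\section{Preliminaries}\label{prelim}

Let $V=\C^N$, with real scalar product $\langle\cdot,\cdot\rangle$, symplectic form $\omega(u,v)=\langle iu,v\rangle$ and primitive $\lambda=\frac12\omega(u,du)$. The Hamiltonian vector field is $X_H=i\nabla H$, its flow is $\phi^t_H$, and the action is $\int\lambda-H\,dt$. Cohomology is singular with rational coefficients, and equivariant cohomology is that of Borel. For a function $f$ we write
\[
[f;a,b]=(\{f<b\},\{f<a\}).
\]

Let $\psi$ be a symplectic map such that $\psi-\id$ has Lipschitz constant less than $1$. Its \emph{generating function} $G$ is defined, up to a constant, by
\[
\psi(u^-)=u^+,\qquad u^\pm=\zeta\pm\tfrac i2\nabla G(\zeta).
\]
For an isotopy generated by Hamiltonians $H_s$ we fix the constants by $G_0=0$ and the Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_sG_s(\zeta)=H_s(u^+).
\end{equation}
Then $-G_s(\zeta)$ is the action of the trajectory from $u^-$ to $u^+$, closed up by a segment. If the Hamiltonian depends on a parameter, the derivative of $G_s$ in this parameter is the integral along the trajectory of the derivative of the Hamiltonian.

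We use the method of broken trajectories \cite{Ch} in the following form. Let $p$ be odd. Every $\zeta\in V^p$ is the sequence of midpoints $\zeta_j=\frac12(v_j+v_{j+1})$ of a unique closed polygon. Let $A(\zeta)=\frac12\sum\omega(v_j,v_{j+1})$ be its area, and let $\|\cdot\|$ be the Euclidean norm of $V^p$. Direct computation gives $\nabla_jA=-i(v_{j+1}-v_j)$ and
\begin{gather}
A(\zeta)=p\sum_{|l|<p/2}\tan\frac{\pi l}{p}\,|c_l|^2\quad\text{for }\ \zeta_j=\sum_{|l|<p/2}c_le^{2\pi ijl/p},\label{fourier}\\
A(\zeta_1,\dots,\zeta_{p+2})=A(\zeta_1,\dots,\zeta_p)+2\omega(\zeta_{p+1}-v_1,\zeta_{p+2}-v_1),\label{stab}
\end{gather}
where $v_1=\zeta_1-\zeta_2+\dots+\zeta_p$.

Given maps $\psi_j$ with generating functions $G^{(j)}$, put $S=A-\sum G^{(j)}(\zeta_j)$. The \emph{defects} $d_j=u^-_{j+1}-u^+_j$ satisfy
\begin{equation}\label{defect}
d_j=\tfrac i2(\nabla_jS+\nabla_{j+1}S),\qquad\text{so}\qquad\|d\|\le\|\nabla S\|.
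\end{equation}
Critical points of $S$ correspond to fixed points of $\psi_p\circ\dots\circ\psi_1$, and the critical values are their actions.

\begin{Definition}
Let $\sG=S^1\times\Z_m$ act unitarily on $V$, and assume that $V_0=V^{S^1}\neq0$. A smooth $\sG$-invariant function $K:V\to[0,\infty)$ is an \emph{$\eps$-model} if
\begin{enumerate}
\item $K^{-1}(0)=\{0\}$, and $K$ is a positive multiple of $|\zeta|^2$ outside a compact set,
\item $\|\nabla^2K\|\le\eps$ everywhere,
\item $iB$ is nilpotent, where $B=\nabla^2K(0)|_{V_0}$.
\end{enumerate}
\end{Definition}

We always take $\eps\le10^{-2}$. Since $K\geq0$, we have $|\nabla K|^2\le2\eps K$, so $\sqrt K$ is $1$-Lipschitz. For $s\in[0,1]$ let $G_s$ be the generating function of $\phi_K^s$. It is invariant and, by \eqref{HJ},
\begin{equation}\label{Gbounds}
\|\nabla^2G_s\|\le2\eps,\qquad \tfrac12K(\zeta)\le K(u^\pm)\le2K(\zeta),\qquad\tfrac s2K\le G_s\le2sK.
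\end{equation}

The skew-symmetric operator $B^{1/2}iB^{1/2}$ is nilpotent, hence zero. Thus $i\,\mathrm{im}B\subset\ker B$. Let $D_s:V_0\to V_0$ be multiplication by $s$ on $\mathrm{im}B$, by $1/s$ on $i\,\mathrm{im}B$, and by $1$ on the orthogonal complement of these spaces. This map is symplectic and equivariant, and
\begin{equation}\label{squeeze}
\langle BD_sw,D_sw\rangle=s^2\langle Bw,w\rangle .
\end{equation}

For $t\in[0,p]$ we define a $\sG$-invariant functional on $V^p$ by
\begin{equation}\label{St}
S_t(\zeta)=A(\zeta)-\sum_{j=1}^pG_{t_j}(\zeta_j),\qquad t_j=\min\{1,\max\{0,t-j+1\}\}.
\end{equation}
It is non-increasing in $t$, and its critical points are the $t$-periodic solutions of $K$. By \eqref{stab}, increasing $p$ only adds to $S_t$ a non-degenerate invariant Hermitian form of signature zero in new variables. By the Thom isomorphism, the cohomology of the pairs $[S_t;a,b]$, $b\le\infty$, and the maps induced by inclusions between them do not depend on $p\geq t$, up to a shift of degree.

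We abbreviate $h^*=\mathrm H^*_{\Z_m}$. If $u$ generates $\mathrm H^2(BS^1)$, every $\sG$-pair has the exact Gysin sequence
\begin{equation}\label{gysin}
\mathrm H^{*-2}_{\sG}\xrightarrow{\ u\ }\mathrm H^*_{\sG}\longrightarrow h^*.
\end{equation}

\section{The normal form}\label{normal}

The Birkhoff normal form is not enough for us, because the energy can be much smaller than every power of the distance to the minimum. We measure errors by powers of the vector field itself. The same idea is used for slow manifolds by MacKay \cite{Mac}.

We work with smooth germs at $0\in V$. Let $\cI$ be an ideal generated by finitely many functions vanishing at $0$. For maps and tensor fields, $f\equiv_jg$ means that the components of $f-g$ belong to $\cI^j$. In families the coefficients are to depend piecewise smoothly on the parameters. Differentiation lowers $j$ by one. We start with $j=300$ and write $\equiv$ for congruence with the current exponent, which never falls below $250$.

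If $v_t\equiv_10$ is a vector field, the generators of $\cI$ satisfy a linear differential equation along its trajectories. Hence its flow preserves $\cI$, and $v_t\equiv_j0$ implies that the flow is $\equiv_j\id$. By Hadamard's lemma, congruences between diffeomorphisms preserving $\cI$ can be composed and inverted. For an autonomous field $v\equiv_10$ with flow $\phi^t_v$ we have
\begin{equation}\label{flow}
v\circ\phi_v^t=D\phi_v^t\,v,\qquad\phi_v^t-\id=\Big(\int_0^tD\phi^s_v\,ds\Big)v,\qquad D\phi^t_v\equiv_1e^{tDv}.
\end{equation}

\begin{Lemma}\label{aver}
Assume that the components of $v$ generate $\cI$ and that the eigenvalues of $Dv(0)$ have modulus less than $10^{-2}$. Let $\cA=\int_0^1(\phi_v^t)^*dt$ act on the module $M$ of functions, of vector fields, or of $1$-forms. Then $\cA$ is bijective on $\cI^jM/\cI^{j+1}M$ for $0\le j\le300$.
\end{Lemma}

\begin{proof}
Since $f\circ\phi^t_v\equiv_1f$, the induced map is linear over the ring of germs. The quotient is generated by the products of $j$ components of $v$ with constant tensors. By \eqref{flow}, $\cA$ acts on these generators by a matrix $\int_0^1e^{t\Lambda}dt$. Each eigenvalue of $\Lambda(0)$ is a sum of at most $j+1$ eigenvalues of $\pm Dv(0)$, so it has modulus less than $2\pi$. Hence the matrix is invertible and the map is surjective. A surjective endomorphism of a finitely generated module over a commutative ring is injective.
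\end{proof}

\begin{Lemma}\label{log}
Let $\psi$ be a symplectic germ fixing $0$, with the eigenvalues of $D\psi(0)$ within $10^{-3}$ of $1$, and let $X=\psi-\id$ generate $\cI$. There is a function $H$ with $H(0)=0$ such that
\[
\phi^1_H\equiv\psi,\qquad X_H\equiv_2 f(DX)X,\quad\text{where } f(s)=s^{-1}\log(1+s).
\]
If a diffeomorphism $g$ preserves $\cI$ and $g\psi\equiv\psi g$, then $g^*X_H\equiv X_H$.
\end{Lemma}

\begin{proof}
The field $v=f(DX)X$ generates $\cI$, and $Dv\equiv_1\log D\psi$. By \eqref{flow}, $\phi^1_v\equiv_2\psi$. For $w\equiv_j0$ with $j\geq2$, the isotopy $\phi_v^{-t}\phi^t_{v+w}$ is generated by $(\phi^t_v)^*w$, so
\begin{equation}\label{var}
\phi^1_{v+w}\equiv_{j+1}\phi^1_v\circ(\id+\cA w).
\end{equation}
By Lemma \ref{aver} we can correct $v$ step by step until $\phi^1_v\equiv\psi$.

Write $\psi^*\lambda-\lambda=dF$ and choose $F'$ with $\cA F'\equiv F$. Then
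\[
\cA\big(\iota_v\omega+d(\lambda(v))\big)=(\phi^1_v)^*\lambda-\lambda\equiv\cA\,dF'.
\]
By Lemma \ref{aver}, $\iota_v\omega\equiv-dH$ for $H=\lambda(v)-F'+\mathrm{const}$. Thus $X_H\equiv v$.

Finally, let $v'=g^*v$. Then $\phi^1_{v'}\equiv\phi^1_v$, so $e^{Dv'}\equiv_1e^{Dv}$. Taking the principal logarithm gives $Dv'\equiv_1Dv$, and \eqref{flow} gives $v'\equiv_2v$. Now \eqref{var} and Lemma \ref{aver} give $v'\equiv v$ by induction.
\end{proof}

\begin{Lemma}\label{integ}
Let $H$ have a strict local minimum $H(0)=0$, and let $\nabla H$ generate $\cI$. If $\nabla f\equiv0$ and $f$ vanishes at the critical points of $H$, then $f$, $\nabla f$ and $\nabla^2f$ are $O(H^{100})$.
\end{Lemma}

\begin{proof}
Near $0$ we have $|\nabla H|^2\le CH$, which gives the claim for the derivatives. The negative gradient trajectory of $H$ starting at $x$ accumulates at critical points. Integrating along it,
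\[
|f(x)|\le C\int_0^\infty|\nabla H|^{251}dt\le C'H(x)^{100}\int_0^\infty|\nabla H|^2dt\le C'H(x)^{101}.\qedhere
\]
\end{proof}

\begin{Theorem}\label{nf}
Fix $\eps>0$.
\begin{enumerate}
\item Let $H$ be as in Theorem \ref{main}, with $z_0=0$ and $H(0)=0$. After a symplectic change of coordinates and multiplication of $H$ by a positive constant, there is an $\eps$-model $K$ with $m=1$ such that $H-K$ and its first two derivatives are $O(K^{100})$.
\item Let $\vp$ be a symplectic germ fixing $0$. Assume that $0$ is an isolated critical point and a local minimum of the generating function $G$ of $\vp^m$, and that $\nabla^2G(0)$ is degenerate and sufficiently small in terms of $\eps$ and $N$. Then in suitable symplectic coordinates there is an $\eps$-model $K$, with an isolated critical point at $0$, such that $\vp\equiv R\,\phi_K^{1/m}$. Here $R$ is the generator of $\Z_m$ and $\cI$ is generated by $\nabla K$.
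\end{enumerate}
\end{Theorem}

\begin{proof}
In case (1) put $m=1$ and $\vp=\phi^1_H$. In case (2) let $H$ be given by Lemma \ref{log} for $\psi=\vp^m$. Then $|\nabla H-\nabla G|\le\frac12|\nabla G|$ near $0$. So $H$ decreases strictly along the negative gradient trajectories of $G$, which converge to $0$, and $H$ has a strict local minimum. In both cases let $\cI$ be generated by $\nabla H$. Then $\vp$ preserves $\cI$, $\vp^*X_H\equiv X_H$ and $\vp^m\equiv\phi_H^1$.

The matrix $L=DX_H(0)$ has imaginary spectrum, and its generalized kernel $V_0$ is non-zero. By Dirichlet's theorem there is $T_0$ such that each non-zero eigenvalue of $T_0L$ is very close, but not equal, to a non-zero element of $2\pi i\Z$. By \eqref{flow}, $\phi_H^{T_0}-\id$ generates $\cI$. Let $H'$ be given by Lemma \ref{log} for $\phi^{T_0}_H$. By the last assertion of that lemma, $\vp$, $\phi^s_H$ and $\phi^t_{H'}$ commute up to $\equiv$. Hence
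\[
g_{(t,j)}=\phi_H^{T_0t}\,\phi_{H'}^{-t}\,\big(\vp\,\phi_H^{-1/m}\big)^j,\qquad 0\le t<1,\quad 0\le j<m,
\]
are symplectic germs with $g_\alpha g_\beta\equiv g_{\alpha+\beta}$ and $g_\alpha^*X_H\equiv X_H$ for $\alpha,\beta\in\sG$. Their linear parts $L_\alpha$ form a representation of $\sG$, in which the fixed space of $S^1$ is $V_0$.

In the coordinates given by the map $\int_{\sG} L_\alpha^{-1}g_\alpha\,d\alpha$ we have $g_\alpha\equiv L_\alpha$. Let $\omega'=d\lambda'$ be the symplectic form in these coordinates. The form $L_\alpha^*\lambda'-\lambda'$ is congruent to the exact form $g_\alpha^*\lambda'-\lambda'$. So the average $\bar\omega$ of $L_\alpha^*\omega'$ equals $\omega'+d\eta$ with $\eta\equiv0$. Moser's method gives a diffeomorphism $\equiv\id$ which takes $\omega'$ to $\bar\omega$. The equivariant Darboux theorem then makes $\bar\omega$ constant. We have obtained symplectic coordinates in which $g_\alpha\equiv L_\alpha$.

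Let $K$ be the average of $H\circ L_\alpha$. Then $\nabla K\equiv\nabla H$, and hence $\vp\equiv R\phi_K^{1/m}$. The critical points of $H$ are fixed by all $L_\alpha$, so $K=H$ there. Lemma \ref{integ} gives the estimate of $H-K$ and shows that $K$ has a strict local minimum.

On the symplectic complement of $V_0$ the Hessian of $K$ is positive definite. There we use the invariant complex structure $L(-L^2)^{-1/2}$, for which the norm of the Hessian is the spectral radius of $L$. On $V_0$ we take any invariant compatible complex structure and make the Hessian small by \eqref{squeeze}. The spectral radius is small by assumption in case (2), and after rescaling $H$ in case (1). It remains to glue $K$ to a small multiple of $|\zeta|^2$ by a radial cut-off in a small ball.
\end{proof}

\section{The equivariant linking}\label{linking}

In this section $K$ is an $\eps$-model and $S_t$ is given by \eqref{St}. We find a cohomology class which lives in a very narrow range of actions and persists over a whole interval of periods.

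\begin{Theorem}\label{key}
Let $c\geq2$ be an even integer, let $\eps\le1/(100N(c+4))$, and put $C_0=4^{25}(2c+9)$. For every $\delta>0$ there are arbitrarily large integers $T$, and numbers $t,a,b$ with
\[
T\le t\le4T-c,\qquad0<a<b\le\delta,\qquad b-a\le C_0a/T,
\]
such that for $p=4T+1$ and $\kappa=T^{-24}$ the inclusion
\[
[S_t;a-\kappa,b-\kappa]\subset[S_{t+c};a+\kappa,b+\kappa]
\]
induces a non-zero map in $h^*$.
\end{Theorem}

We begin with the restriction $S^0_t$ of $S_t$ to the fixed space $E_0=V_0^p$. There we have the classical linking of Benci and Rabinowitz \cite{BR}.

\begin{Lemma}\label{slow}
For every $\delta>0$ there are arbitrarily large integers $T$ and numbers
\[
4T^{-23}\le a_0<b_0\le\min\{\delta/2,\ 4^{25}a_0\}
\]
such that, for $p=4T+1$, some class $\xi_0\in h^*(E_0,\{S^0_{4T}<2a_0\})$ has non-zero restriction to $[S^0_T;a_0,b_0]$.
\end{Lemma}

\begin{proof}
By \eqref{stab} it suffices to prove this for some odd $p\geq4T$. We take $p=4^{2J}+1$ with $J$ large.

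Let $E^+\subset E_0$ be spanned by the Fourier modes $l>0$. Let $\mathsf S$ be the image under $D_{1/p}$ of the sphere of radius $p^{-5}$ in $E^+$. By \eqref{fourier}, \eqref{Gbounds} and \eqref{squeeze},
\[
S^0_t\geq\big(\pi p^{-1}-p^{-2}\big)p^{-10}-Cp^{-12}\geq p^{-11}\quad\text{on }\mathsf S,\qquad 0\le t\le p.
\]
The group $\Z_m$ preserves $\mathsf S$ and its co-orientation. Let $\xi\in h^*(E_0,E_0\setminus\mathsf S)$ be its Thom class, and put
\[
\sigma(t)=\sup\big\{b>0:\ \xi\text{ vanishes on }(\{S^0_t<b\},\{S^0_t\le0\})\big\}.
\]
This function is non-increasing, and $\sigma\geq p^{-11}$.

Fix a small $r>0$. There is $\gamma>0$ with $K(w)\geq\gamma(|w|^2-r^2/2)$ for all $w$. Fix an odd $p_0\geq5+16/\gamma$. By \eqref{stab}, $S^0_{p_0}$ is the direct sum of the corresponding functional on $V_0^{p_0}$ and a form $Q$ of signature zero. Let $E^-$ be the sum of the modes $l\le0$ in $V_0^{p_0}$ and a maximal negative subspace of $Q$. Let $e=(e^{2\pi ij/p_0}e_0)_j\in V_0^{p_0}$, where $|e_0|=1$, and consider the disc
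\[
\mathsf D=\{xe+w:\ 0\le x\le r,\ w\in E^-,\ \|w\|\le R_0\}.
\]
We have $S^0_{p_0}\le A\le4x^2$ on $\mathsf D$. On the face $x=r$ the mean of $|\zeta_j|^2$ over $j\le p_0$ is at least $r^2$, so $S^0_{p_0}\le4r^2-p_0\gamma r^2/4\le0$ there. Also $S^0_{p_0}\to-\infty$ as $\|w\|\to\infty$. Hence $S^0_{p_0}\le0$ on $\partial\mathsf D$ for large $R_0$.

The form $A$ is positive on $D_{1/p}E^+$ and non-positive on $E^-$, and these spaces have complementary dimensions. So they are complementary. For large $p$ the small sphere $\mathsf S$ therefore meets $\mathsf D$ transversally in exactly one point. Thus $\sigma(t)\le4r^2$ for $t\geq p_0$.

The product of the $J$ ratios $\sigma(4^j)/\sigma(4^{j+1})$, $J\le j<2J$, is at most $p^{11}$. Hence $\sigma(T)\le4^{23}\sigma(4T)$ for some $T=4^j\geq4^J$. Put $a_0=\sigma(4T)/3$ and $b_0=2\sigma(T)$. The required inequalities hold for small $r$ and large $J$. Since $2a_0<\sigma(4T)$, the restriction of $\xi$ to $(E_0,\{S^0_{4T}\le0\})$ lifts to a class $\xi_0$ on $(E_0,\{S^0_{4T}<2a_0\})$. Since $b_0>\sigma(T)$, the restriction of $\xi_0$ to $[S^0_T;a_0,b_0]$ is non-zero.
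\end{proof}

Fix $T,a_0,b_0$ as in Lemma \ref{slow}. Put $\hat S_t=S_t-\kappa t$ for $t\le4T$, and $\hat S_t=\hat S_{4T}$ for $t\geq4T$. We now treat the period as a variable, as one treats a Lagrange multiplier. Let $\beta:\R\to[a_0,b_0]$ be equal to $a_0$ on $(-\infty,0]$, equal to $b_0$ on $[T,\infty)$, and affine in between. Define
\[
\cX_s=\{(\zeta,t)\in V^p\times[T,\infty):\ \hat S_t(\zeta)<\beta(s-t)\}.
\]
These $\sG$-spaces increase with $s$, and $\cX_s=\cX_T$ for $s\le T$. Consider the following condition.

\medskip
\noindent$(*)$\quad For all $t\in[T,4T-c]$ and $a_0\le a\le b\le b_0$ with $b-a\le(2c+9)b_0/T$, the inclusion $[\hat S_t;a,b]\subset[\hat S_{t+c};a,b]$ induces zero in $h^*$.
\medskip

\begin{Lemma}\label{torsion}
Put $c_1=2(c+4)$. If $(*)$ holds and $s+c_1\le4T$, then the restriction $h^*(\cX_{s+c_1},\cX_T)\to h^*(\cX_s,\cX_T)$ is zero.
\end{Lemma}

\begin{proof}
Let $P_s=(\cX_s,\cX_{s-c_1-1})$. The translation $\mathcal T(\zeta,t)=(\zeta,t+c+2)$ maps $P_s$ into $P_{s+c+4}$. Shorter translations give a homotopy of maps of pairs from $\mathcal T$ to the inclusion.

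Let $I\subset[t_1,t_1+2]$ be an interval in $[T,\infty)$, and put $a=\beta(s-c_1-1-t_1)$, $b=\beta(s-t_1)$. Over $I$ the map $\mathcal T$ factors as
\[
P_s|_I\subset[\hat S_{t_1+2};a,b]\times I\longrightarrow[\hat S_{t_1+2+c};a,b]\times(I+c+2)\subset P_{s+c+4}|_{I+c+2}.
\]
If $t_1\geq s$, then $a=b$. Otherwise $(*)$ applies, provided that $s+c+2\le4T$. In both cases $\mathcal T$ induces zero over $I$.

Let $U_1,U_2\subset[T,\infty)$ be the complements of the even and of the odd integers. Translation by $c+2$ preserves this cover, and $\mathcal T$ induces zero over $U_1$, $U_2$ and $U_1\cap U_2$. By the Mayer--Vietoris sequence, a class pulled back once by $\mathcal T$ is the coboundary of a class over $U_1\cap U_2$. By naturality, the second pull-back is zero. So $h^*(P_{s'+c_1})\to h^*(P_{s'})$ is zero whenever $s'+c_1\le4T$.

Now let $\alpha\in h^*(\cX_{s+c_1},\cX_T)$, and suppose that $\alpha$ vanishes on $(\cX_{s'-1},\cX_T)$ for some $s'\le s$. Its restriction to $(\cX_{s'+c_1},\cX_T)$ then lifts to $P_{s'+c_1}$. The lift vanishes on $P_{s'}$, so $\alpha$ vanishes on $(\cX_{s'},\cX_T)$. Induction from $s'\le T$ up to $s'=s$ completes the proof.
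\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
It suffices to show that $(*)$ fails. Indeed, if it fails for $t,a,b$, then $t$, $a+\kappa(t+1)$ and $b+\kappa(t+1)$ satisfy the assertion. Suppose that $(*)$ holds.

Write $V^p=E_0\oplus Z$ with $Z=(V_0^\perp)^p$. Split $Z=Z^-\oplus Z^0\oplus Z^+$, where $Z^\pm$ is spanned by the modes with $\pm\tan(\pi l/p)>2\eps$. Then
\[
\dim_\C Z^0\le N(6\eps T+2).
\]
By invariance, $\nabla G_s(w)\in V_0$ for $w\in V_0$. Hence $|G_s(w+z)-G_s(w)|\le\eps|z|^2$ for $z\in V_0^\perp$. For $w\in E_0$ this gives
\begin{equation}\label{pm}
S_t(w+z)\geq S^0_t(w)\quad(z\in Z^+),\qquad S_t(w+z)\le S^0_t(w)-\eps\|z\|^2\quad(z\in Z^-).
\end{equation}

Let $\Xi$ be the $\sG$-equivariant cross product of $\xi_0$ with the Thom class of $Z^+$ in $Z$. By the first inequality in \eqref{pm}, it defines a class on $(V^p,\{S_{4T}<2a_0\})$. Since $4T\kappa\le a_0$, we can pull it back to $(\cX_{4T},\cX_T)$.

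By Lemma \ref{torsion} and \eqref{gysin}, restriction from $(\cX_{s+c_1},\cX_T)$ to $(\cX_s,\cX_T)$ takes every equivariant class to a multiple of $u$. So the restriction of $\Xi$ to $(\cX_{2T},\cX_T)$ is divisible by $u^{[T/(c+4)]}$.

By the second inequality in \eqref{pm}, the slice $t=T$ of this pair contains
\[
[S^0_T;a_0,b_0]\times\big(Z^-,\{\eps\|z\|^2>b_0\}\big).
\]
The equivariant cohomology of this product is the free $\Q[u]$-module $h^*[S_T^0;a_0,b_0]\otimes\Q[u]$, times the Thom class of $Z^-$. Here $\Xi$ corresponds to the product of the non-zero restriction of $\xi_0$ with the Euler class of $Z^0$. As $S^1$ has no fixed vectors in $Z^0$, this Euler class is a non-zero multiple of $u^{\dim_\C Z^0}$. Therefore $[T/(c+4)]\le N(6\eps T+2)$, which is false for large $T$.
\end{proof}

\section{Proof of the degenerate Liapunov center theorem}\label{proofmain}

We first show that the solutions we want can be recognized by the area they enclose. A bar denotes the mean value over a period.

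\begin{Lemma}\label{area}
Let $H$ have a local minimum $H(0)=0$. Let $z_k\to0$ be non-stationary $\tau_k$-periodic solutions with energies $e_k$, and assume that $\oint_{z_k}\lambda\geq(1+\gamma)\tau_ke_k$ for a fixed $\gamma>0$. Then the $z_k$ satisfy the conclusions of Theorem \ref{main}.
\end{Lemma}

\begin{proof}
Put $y=z_k-\bar z_k$ and $M=\nabla^2H(0)$. Taylor's formula at $\bar z_k$ gives
\begin{gather*}
e_k=H(\bar z_k)+\tfrac12\overline{\langle My,y\rangle}+o\big(\overline{|y|^2}\big),\\
\frac1{\tau_k}\oint_{z_k}\lambda=\tfrac12\overline{\langle\nabla H(z_k),y\rangle}=\tfrac12\overline{\langle My,y\rangle}+o\big(\overline{|y|^2}\big).
\end{gather*}
Since $H(\bar z_k)\geq0$, it follows that $\gamma e_k=o(\overline{|y|^2})$. Hence $\overline{|\dot y|^2}=\overline{|\nabla H(z_k)|^2}\le Ce_k=o(\overline{|y|^2})$. By Wirtinger's inequality the minimal periods tend to infinity. Finally, $My=\nabla H(z_k)-\nabla H(\bar z_k)+o(|y|)$. Subtracting mean values, we get $\overline{|My|^2}=o(\overline{|y|^2})$.
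\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $c=2$, take $\eps$ as in Theorem \ref{key}, and let $K$ be given by Theorem \ref{nf}(1). Let $T,t,a,b$ be given by Theorem \ref{key} with $\delta=1$. Fix a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
\tilde K=K+\chi(\sqrt T\,K)(H-K).
\]
Then $\|\tilde K-K\|_{C^2}\le CT^{-49}$, and $\tilde K\geq K/2$ for large $T$. Define $\tilde S_\tau$ by \eqref{St} with $\tilde K$ in place of $K$. By the remark after \eqref{HJ}, $|\tilde S_\tau-S_\tau|<\kappa$. So the inclusion in Theorem \ref{key} factors through
\begin{equation}\label{incl}
[\tilde S_t;a,b]\subset[\tilde S_{t+2};a,b],
\end{equation}
which is therefore non-zero in cohomology.

We claim that for some $\tau\in[t,t+2]$ the Hamiltonian $\tilde K$ has a $\tau$-periodic solution with action in $[a,b]$ and energy at most $b-a$. Suppose not. For $j-1\le\tau\le j$ we have $-\partial_\tau\tilde S_\tau=\tilde K(u_j^+)\geq0$. Consider the set where $a\le\tilde S_\tau\le b$ and $\tilde K(u^+_j)\le b-a$. A sequence in this set along which $\nabla\tilde S_\tau\to0$ is bounded, by \eqref{defect} and the properness of $\tilde K$. It would accumulate at a solution of the excluded kind. So $\|\nabla\tilde S_\tau\|$ is bounded away from zero on this set.

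For large $\Lambda$, the solutions of $\zeta'(\tau)=-\Lambda\nabla\tilde S_\tau(\zeta)$ therefore satisfy $\frac d{d\tau}\tilde S_\tau(\zeta(\tau))\le0$ everywhere, and $\frac d{d\tau}\tilde S_\tau(\zeta(\tau))\le-(b-a)$ while the value lies in $[a,b]$. This flow deforms the inclusion \eqref{incl} to a map into $\{\tilde S_{t+2}<a\}$, a contradiction.

The solution $z$ just found has energy $e\le C_0a/T$. So it lies in $\{K<T^{-1/2}\}$, solves \eqref{ham}, and tends to $0$ as $T\to\infty$. It is non-stationary, because its action is positive. Since $\tau\le4T$,
\[
\oint_z\lambda\geq\tau e+a\geq\Big(1+\frac1{4C_0}\Big)\tau e.
\]
This inequality is unaffected by symplectic changes of coordinates and by rescaling $H$. Lemma \ref{area}, applied in the original coordinates, completes the proof.\qed

\section{Proof of the multiplicity theorem}\label{proofmult}

Let $n\geq2$, and write the star-shaped hypersurface as $\Sigma=\{\rho=1\}\subset\C^n$, where $\rho$ is positively homogeneous of degree $2$. Throughout this section we assume that $\Sigma$ has only finitely many prime closed characteristics $x_1,\dots,x_r$. Their actions are denoted by $\ell_1,\dots,\ell_r$.

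\subsection{Proof of Theorem \ref{sdm}}
Suppose that $x=x_1$ is a partially degenerate minimum, and rescale so that $\ell_1=1$. Put $N=n-1$ and $c=2r+4$, and take $\eps$ as in Theorem \ref{key}. The origin is an isolated fixed point of every iterate of the Poincar\'e map $\vp$. By Theorem \ref{nf}(2) we may assume that $\vp\equiv R\phi_K^{1/m}$ for an $\eps$-model $K$.

Let $T,p,\kappa,t,a,b$ be given by Theorem \ref{key}, with $\delta$ small and $T$ large. We shall prove the following statement.

\medskip
\noindent$(**)$\quad For every even $k\in[t+1,t+c-1]$, the interval $[km+a,km+b]$ contains an integer multiple of some $\ell_j$.
\medskip

This leads to a contradiction. There are at least $r+1$ such $k$, so two of them, $k<k'$, give the same $j$. Then $(k'-k)m$ is within $\delta$ of $\ell_j\Z$. Since $k'-k\le c$, for small $\delta$ this forces $\ell_j$ to be rational. But then $\ell_j\Z$ does not meet $\Z+(0,\delta]$ for small $\delta$.

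In the proof of $(**)$ the constants do not depend on $\delta$, $T$ or $k$.

\smallskip\noindent\emph{Step 1. Coordinates near $x$.}
Choose a one-parameter unitary group $R_\vt$ with $R_1=R$. The germ $g=(R\phi_K^{1/m})^{-1}\vp$ is $\equiv\id$. Multiplying its generating function by a cut-off function of $\vt$, we join $\id$ to $g$ by germs $g_\vt\equiv\id$ which are independent of $\vt$ near $0$ and near $1$. The path $\vp_\vt=R_\vt\phi_K^{\vt/m}g_\vt$ extends smoothly to $\R$ by $\vp_{\vt+1}=\vp_\vt\vp$. It is generated by a $1$-periodic Hamiltonian $P(\vt,\zeta)$ with $P(\vt,0)=0$.

Put $\psi_\vt=\vp_\vt\vp^m\vp_\vt^{-1}$, and let $G^\vt$ be its generating function with $G^\vt(0)=0$. We have $R_\vt^{-1}\psi_\vt R_\vt\equiv\phi^1_K$. By Lemma \ref{integ} and \eqref{HJ},
\begin{equation}\label{Gtheta}
G^\vt\circ R_\vt-G_1=O(K^{100})\ \text{ together with its gradient},\qquad\partial_\vt G^\vt=P(\vt,u^+)-P(\vt,u^-).
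\end{equation}

Near the circle $\mathsf C=\{\pi|z|^2=1\}\times\{0\}\subset\C\times V$ consider
\[
F_0(z,\zeta)=\pi|z|^2-1+P\big(\tfrac1{2\pi}\arg z,\zeta\big).
\]
The circle is a closed characteristic of $\{F_0=0\}$ with action $1$ and Poincar\'e map $\vp$. By the neighborhood theorem for hypersurfaces, there is a symplectic embedding $\iota$ of a neighborhood of $\mathsf C$ which takes $\mathsf C$ to $x$ and $\{F_0=0\}$ to $\Sigma$.

We can choose $R_\vt$ so that the germ of $\iota$ extends to a compactly supported Hamiltonian diffeomorphism $\Theta$ of $\C^n$. To see this, join $\mathsf C$ to $x$ by loops of positive action. Since $2n\geq4$, general position and rescaling make them embedded loops of action $1$. Extend this isotopy to symplectic germs by the isotropic neighborhood theorem. The last germ differs from $\iota$ by a symplectic germ of $T^*S^1\times V$ which fixes $\mathsf C$ pointwise. Conjugation by the dilations $(\vt,s^2I,s\zeta)$, $s\to0$, deforms it to the germ determined by a loop in $\mathrm{Sp}(2N)$. Changing the logarithm of $R$ by a multiple of $2\pi i$ on one eigenline, we make this loop contractible. So $\iota$ is symplectically isotopic to the inclusion. The action of the circle is constant along this isotopy, so the isotopy is Hamiltonian and can be cut off.

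Let $F$ be the product of $F_0\circ\Theta^{-1}$ with a cut-off function which equals $1$ near $x$ and has small support. Then $F=0$ on $\Sigma$. Define
\[
\Phi_\tau=\Theta^{-1}\circ\phi^\tau_{\rho-1}\circ\phi^m_F\circ\Theta,\qquad|\tau|\le L,
\]
where $L$ is a large constant. Near $\mathsf C$ the map $\Phi_0$ preserves the angle $\arg z=2\pi\vt$, acts on $\zeta$ by $\psi_\vt$, and fixes the points with $\zeta=0$.

\smallskip\noindent\emph{Step 2. A global functional.}
Cut the four isotopies defining $\Phi_\tau$ into an even number $e$ of short pieces, with generating functions $G^{(1)},\dots,G^{(e)}$. Then
\[
\bG(y,\xi,\tau)=\sum_{i=1}^eG^{(i)}(\xi_i)-A(\xi_1,\dots,\xi_e,y)
\]
generates $\Phi_\tau$: the equation $\nabla_\xi\bG=0$ describes the trajectories from $u$ to $\Phi_\tau(u)$ whose endpoints have midpoint $y$, and there $i\nabla_y\bG=\Phi_\tau(u)-u$. Put
\[
\bS=A(y_1,\dots,y_p)-\sum_{j=1}^k\bG(y_j,\xi^j,\tau).
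\]
This is a $C^1$ function of $\mathbf y=(y_j,\xi^j)$ and $\tau\in[-L,L]$.

A critical point of $\bS$ is a $k$-periodic orbit of $\Phi_\tau$ such that, by \eqref{HJ}, the values of $\rho-1$ on its $k$ arcs of the flow of $\rho-1$ add up to zero. The flows of $\rho-1$ and $F$ preserve $\Sigma$ and its two sides. So these values have the same sign, and hence vanish. On $\Sigma$ both flows follow the characteristics, and the contributions of $\Theta$ and $\Theta^{-1}$ to the action cancel. Thus every critical value of $\bS$ lies in $\bigcup_j\ell_j\Z$.

The Palais--Smale condition holds. Indeed, $\rho-1$ is proper and bounded below, so a bound on $\partial_\tau\bS$ bounds the pieces of its flow. A bound on $\nabla_{\mathbf y}\bS$ bounds the defects between consecutive pieces, and hence all of $\mathbf y$.

The function $\bS-k\tau$ is homogeneous of degree $2$ in $\mathbf y$, apart from the compactly supported generating functions coming from $F$ and $\Theta$. Hence
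\[
|\langle\nabla_{\mathbf y}\bS,\mathbf y\rangle-2(\bS-k\tau)|\le Ck,
\]
with $C$ independent of $L$. Fix $L\geq C+m+3$. In the band $km\le\bS\le km+1$, the function $\bS$ decreases at rate at least $1$ along the field $\mathbf y$ where $\tau\geq L-1$, and along $-\mathbf y$ where $\tau\le1-L$. Using these fields near $\tau=\pm L$ and a pseudo-gradient elsewhere, we obtain the usual deformation lemma. So $(**)$ will follow once we show that
\begin{equation}\label{goal}
\mathrm H^*[\bS;km+a,km+b]\neq0.
\end{equation}

\smallskip\noindent\emph{Step 3. Localization of the class.}
Put $W=b-a$, so that $pW\le C\delta$. With $d_j$ the defects of $S_k$, define the bounded invariant open set
\[
\cO=\Big\{w\in V^p:\ \max_jK(w_j)<p^{-1/3},\ \ \sum_j|d_j(w)|<\delta^{1/3}\Big\}.
\]
Let $\eta$ be the time-$\sqrt p$ map of the negative gradient flow of $S_k$. Consider a trajectory of duration $\sqrt p$ along which $S_k$ drops by at most $W$, and which has a point with $G_1(w_j)\le W$ for some $j$. We claim that it lies in $\cO$.

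By the Cauchy--Schwarz inequality its diameter is at most $(W\sqrt p)^{1/2}\le Cp^{-1/4}$. At one of its points $\|\nabla S_k\|^2\le W/\sqrt p$. By \eqref{defect}, $\sum|d_j|\le Cp^{-1/4}$ at this point. Recall that $K(u_j^-)=K(u_j^+)$ and that $\sqrt K$ is $1$-Lipschitz. With \eqref{Gbounds} this gives $\max_j\sqrt{K(w_j)}\le Cp^{-1/4}$ at this point, and then on the whole trajectory.

Next, by considering unit time intervals, we see that every point of the trajectory is within $\sqrt W$ of a point where $\|\nabla S_k\|\le\sqrt W$. The map $w\mapsto d(w)$ is $3$-Lipschitz. So $\sum|d_j|\le4\sqrt{pW}\le C\sqrt\delta$ on the whole trajectory, and the claim follows.

Note that $S_k-S_{k+1}=G_1(w_{k+1})$. By the claim,
\[
\cC=\{w:\ S_k(w)\le b+\kappa,\ \ S_{k+1}(\eta(w))\geq a+\kappa\}
\]
is a compact subset of $\cO$, and $S_k\geq a+\kappa$ on $\cC$. Likewise $S_{k-1}-S_k=G_1(w_k)$, so $\eta$ maps $\{S_{k-1}<b-\kappa\}$ into $\cO\cup\{S_k<a-\kappa\}$.

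By Theorem \ref{key}, some class on $[S_{k+1};a+\kappa,b+\kappa]$ has non-zero restriction to $[S_{k-1};a-\kappa,b-\kappa]$. Its pull-back by $\eta$ is a class
\[
\alpha\in h^*\big(\{S_k<b+\kappa\},\ \{S_k<b+\kappa\}\setminus\cC\big).
\]
The map $\eta^2$ is homotopic to the inclusion of these two pairs. By excision we conclude that
\begin{equation}\label{local}
\alpha\text{ has non-zero restriction to }[S_k|_\cO;a-\kappa,b-\kappa].
\end{equation}

\smallskip\noindent\emph{Step 4. Splitting of $\bS$.}
Along $\mathsf C$ the derivative $D\Phi_0$ has no eigenvalue $-1$. So for $(y,\tau)$ near $\mathsf C\times\{0\}$ the corresponding critical point of $\bG(y,\cdot,\tau)$ is non-degenerate. By the Morse lemma with parameters,
\[
\bG=G^{\rm loc}(y,\tau)+|\xi'|^2-|\xi''|^2
\]
on a disc bundle of fixed size, where $G^{\rm loc}$ is a generating function of $\Phi_\tau$. The description of $\Phi_0$ in Step 1 gives $G^{\rm loc}(z,\zeta,0)=G^\vt(\zeta)-m$ for $\arg z=2\pi\vt$. By \eqref{HJ}, the function $\partial_\tau G^{\rm loc}(\cdot,0)$ vanishes on $\mathsf C$ and has non-zero derivative in $|z|$ there.

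We parametrize the points $y_j=(z_j,\zeta_j)$ by
\[
z_j=e^{2\pi i\vt}\,\frac{\sqrt{2J_j}+\sqrt{2J_{j+1}}}2\,(1+i\mu_j),\qquad\zeta_j=R_\vt w_j,\qquad\sum_j\mu_j=0,
\]
where $(\vt,w)\in(\R/m\Z)\times_{\Z_m}\cO$, the $J_j$ are close to $1/2\pi$, and the $\mu_j$ are small. The numbers $\sqrt{2J_j}$ are the real parts of the vertices of the polygon $e^{-2\pi i\vt}z$. The trapezoid rule gives
\[
A(z)=-\sum_j\mu_j(J_{j+1}-J_j).
\]
For $j\le k$ write $G^{\rm loc}(y_j,0)=G^\vt(\zeta_j)-m+\mu_jf_j$, where $f_j$ is a smooth function of $(\vt,\mu_j,\zeta_j)$. For $j>k$ put $f_j=0$. We introduce the new variables
\[
\nu_j=J_{j+1}-J_j+f_j-\frac1p\sum_if_i,\qquad Y=\frac1k\sum_{j=1}^k\int_0^1\partial_\tau G^{\rm loc}(y_j,s\tau)\,ds.
\]
Then $\sum\nu_j=0$. By \eqref{Gtheta} and the definition of $\cO$,
\begin{equation}\label{split}
\bS=km+S_k(w)+Q+O(p^{-32}),\qquad Q=-\sum_j\mu_j\nu_j-(k\tau)Y-\sum_{j\le k}\big(|\xi_j'|^2-|\xi''_j|^2\big).
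\end{equation}
The error term is smaller than $\kappa/2$.

Let us check that $(\vt,w)$ and $v=(\mu,\nu,k\tau,Y,\xi',\xi'')$ are valid coordinates for $w\in\cO$ and $\|v\|\le10\sqrt W$. By \eqref{Gtheta}, for $j\le k$,
\[
2\pi f_j=P(\vt,R_\vt u_j^+)-P(\vt,R_\vt u_j^-)+O(|\mu_j|+p^{-33}),
\]
where the $u_j^\pm$ are those of $w$. The partial sums of the $f_j$ therefore telescope, up to the defects. Also $\sum(|\mu_j|+|\nu_j|)\le C\sqrt{pW}$. Hence
\[
\max_j|J_j-J_1|\le C\big(\max_j|w_j|+\delta^{1/3}+p^{-32}\big),
\]
which is as small as we please. So for $J_1$ in a fixed small interval around $1/2\pi$, all the $y_j$ lie in the domain of $G^{\rm loc}$ and close to one point of $\mathsf C$. On this interval, with the other new variables fixed, $\partial Y/\partial J_1$ is bounded away from zero, and $Y$ is small at the midpoint. Thus $Y$ can replace $J_1$, and we obtain an open embedding.

By parallel transport along short arcs we regard $v$ as a point of a vector bundle over the circle of angles $\vt$. We write $Q=|v^+|^2-|v^-|^2$. The bundle of the $v^-$ is the sum of a trivial bundle and $k$ copies of a fixed one. It is orientable, because $k$ is even.

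\smallskip\noindent\emph{Step 5. Conclusion.}
Let $\mathbf C$ be the compact set given in these coordinates by $w\in\cC$, $v^-=0$, $|v^+|^2\le2W$. By \eqref{split}, $\bS>km+a$ on $\mathbf C$. On $\mathbf C\cap\{\bS<km+b\}$ we have $S_k(w)<b+\kappa$ and $|v^+|^2<W$.

The class $\alpha$ is $\Z_m$-equivariant, so it defines a class on the associated bundle over the circle. Multiply it by the Thom class of the $v^-$. By excision the product extends to a class on $\{\bS<km+b\}$ supported in $\mathbf C$. This gives an element of $\mathrm H^*[\bS;km+a,km+b]$.

By \eqref{split} again, the pair $[\bS;km+a,km+b]$ contains, over $\vt=0$, the product
\[
[S_k|_\cO;a-\kappa,b-\kappa]\times\big(\{|v^-|^2\le2W\},\{|v^-|^2=2W\}\big).
\]
Our class has non-zero restriction to this product, by \eqref{local}. This proves \eqref{goal}, and with it Theorem \ref{sdm}.\qed

\subsection{Proof of Theorem \ref{ekeland}}
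We follow the scheme of \cite{CGG}, with Theorem \ref{sdm} taking the place of the lower bound on the indices. The use of a local class of top degree also appears in \cite{CGG2}. The case $n=1$ is trivial.

Let $\mu$ and $\hat\mu$ be the Conley--Zehnder index and the mean index. If all iterates of a closed characteristic $z$ are non-degenerate, then
\begin{equation}\label{index}
\mu(z^k)=k\hat\mu(z)+\sum_{i=1}^{e}\big(1-2\{k\theta_i\}\big),\qquad e\le n-1,
\end{equation}
where $e^{\pm2\pi i\theta_i}$ are the multipliers of modulus one and $\{\cdot\}$ is the fractional part; see \cite[Section 2.1]{CGG2}.

Let $SH^t$ be the filtered symplectic homology of the domain bounded by $\Sigma$, for $t>0$ not an action. Let $SH(y)$ be the local symplectic homology of a closed, possibly iterated, characteristic $y$. Both are defined over $\Z$. We need the following facts for coefficients in a field; see \cite[Section 2]{CGG}.

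\begin{itemize}
\item[(S1)] For small $t$, the space $SH^t$ is one-dimensional and has degree $n$. It changes only when $t$ crosses an action. There we have an exact sequence
\[
\dots\to SH_j^{t-}\to SH_j^{t+}\to\textstyle\bigoplus_ySH_j(y)\to SH^{t-}_{j-1}\to\cdots,
\]
where $y$ runs over the orbits of action $t$. The space $SH(y)$ is the homology of a complex with two generators, of degrees $\mu(z)$ and $\mu(z)+1$, for each orbit $z$ into which $y$ splits under a small non-degenerate perturbation. In particular, the Euler characteristic of $SH^t$ is $(-1)^n$.
\item[(S2)] There is $C_1$ such that $SH^t\to SH^{t+C_1}$ is zero for all $t$; see \cite{GS}.
\item[(S3)] Over $\mathbb F_2$ we have $\dim SH^{2t}\geq\dim SH^t$; see \cite{Se,ShZ}.
\item[(S4)] Over $\Q$ we have $SH_j(y)\cong CH_j(y)\oplus CH_{j-1}(y)$, where $CH(y)$ is a subspace of the local Floer homology $HF(y)$ of the Poincar\'e map \cite{GG2,Fe}. If $y$ is a non-degenerate iterate of a prime orbit without real negative multipliers, then $CH(y)=\Q$ in degree $\mu(y)$.
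\item[(S5)] Let the Poincar\'e map of $y$ be $C^1$-close to the identity, with generating function $G$. Let $d$ be the even integer nearest to $\hat\mu(y)$. Then $HF(y)$ is the local Morse homology of $-G$, shifted by $d-n+1$; see \cite{Gi,GG1}. So it vanishes above degree $d+n-1$, and it is non-zero in this degree only if $G$ has a strict local minimum.
\end{itemize}

Now let $\Sigma$ be convex. It is a $C^\infty$-limit of positively curved hypersurfaces all of whose closed characteristics are non-degenerate. On these, $\mu\geq n+1$ by \cite{HWZ,LZ}. We use only such perturbations. By \eqref{index} and (S1), we have $\hat\mu(x_j)\geq2$, and $SH(y)$ lies in degrees between $\hat\mu(y)-n+1$ and $\hat\mu(y)+n$.

Let $Q_0$ be a common multiple of the orders of those multipliers of $x_1,\dots,x_r$ which are roots of unity. Call $T$ \emph{$\eta$-recurrent} if for every $j$ there are $k_j\in Q_0\Z$ and $d_j\in2\Z$ with
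\[
|k_j\ell_j-T|<\eta,\qquad|k_j\hat\mu(x_j)-d_j|<\eta,\qquad\operatorname{dist}(k_j\theta,\Z)<\eta
\]
for every multiplier $e^{2\pi i\theta}$ of $x_j$ of modulus one. By the recurrence of linear flows on tori, the $\eta$-recurrent numbers have bounded gaps. Below, $\eta$ is small and $T$ is large. Since $d_j=T\hat\mu(x_j)/\ell_j+O(\eta)$, any two of the $d_j$ are either equal or as far apart as we wish. Put $T^+=T+\frac12\min\ell_j$.

\begin{Lemma}\label{gap}
For small $\eta$ and large $\eta$-recurrent $T$, and for coefficients in $\mathbb F_2$ or $\Q$, the space $SH^{T^+}$ is one-dimensional. For some $i$ it has degree $d_i+n$, and $SH_{d_i+n}(x_i^{k_i})\neq0$.
\end{Lemma}

\begin{proof}
We first show that $SH(x_j^{k_j+l})$ vanishes below degree $d_j+n+1$ for $1\le l\le C_1/\ell_j+1$. Put $k=k_j$ and $g=\gcd(k,l)$. A multiplier $\Lambda$ of $x_j$ with $\Lambda^{k+l}=1$ or $\Lambda^l=1$ satisfies $\Lambda^k=1$, and hence $\Lambda^g=1$. So if $M$ is the linearized Poincar\'e map of $x_j^g$, the matrix $\sum_{0\le i<(k+l)/g}M^i$ is invertible. It follows that, under a small perturbation, $x_j^{k+l}$ splits into orbits of the form $z^{(k+l)/g}$ with $z$ close to $x_j^g$.

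Let $\theta$ be one of the numbers $\theta_i$ of $z$. Then $k\theta/g$ is within $2\eta$ of $\Z$. Either $l\theta/g$ is at distance more than $2\eta$ from $\Z$, or $\theta$ tends to an integer with the perturbation. In both cases the fractional parts of $l\theta/g$ and $(k+l)\theta/g$ differ by at most $2\eta$. So \eqref{index} gives
\[
\mu(z^{(k+l)/g})=d_j+\mu(z^{l/g})\geq d_j+n+1,
\]
as claimed.

Suppose that $SH_s^{T^+}\neq0$. By (S1) and (S2), there are orbits $x_i^{k}$ with $k\le k_i$ and $x_j^{k_j+l}$ with $l\geq1$, with actions within $C_1$ of $T^+$, such that $SH_s(x_i^k)\neq0$ and $SH_{s+1}(x_j^{k_j+l})\neq0$. Both $d_i$ and $d_j$ are within a bounded distance of $s$, so $d_i=d_j$. Thus
\[
d_i+n\le s\le k\hat\mu(x_i)+n.
\]
This forces $k=k_i$ and $s=d_i+n$. All degrees in $SH^{T^+}$ therefore have the parity of $n$, and the Euler characteristic shows that the dimension is one.
\end{proof}

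Take an open interval which contains no action. Its image under multiplication by a large power of $2$ contains some $T^+$. By (S3) and Lemma \ref{gap}, $\dim SH^t\le1$ over $\mathbb F_2$ for every $t$. By universal coefficients and (S1), $\dim SH^t=1$ over $\Q$ for every $t$.

From now on the coefficients are $\Q$. Let $s(t)$ be the degree of $SH^t$; it has the parity of $n$. At an action $t$, by (S1), either $\bigoplus_ySH(y)=0$, or this sum is two-dimensional with degrees $s(t-)+1$ and $s(t+)$. By (S4) these degrees are consecutive. Hence
\begin{equation}\label{jump}
s(t+)-s(t-)\in\{0,2\}.
\end{equation}

Apply Lemma \ref{gap} along a sequence $\eta\to0$. We may assume that it always gives the same orbit $x=x_i$; write $k,d$ for $k_i,d_i$. Since $SH_{d+n}(x^k)\neq0$, every small perturbation has an orbit close to $x^k$ with index at least $d+n-1$. By \eqref{index}, all multipliers of $x$ have modulus one. So those of $x^k$ tend to $1$ as $\eta\to0$. In suitable linear symplectic coordinates the linearized Poincar\'e map of $x^k$ then tends to the identity. By (S4) and (S5), its generating function has a strict local minimum.

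If some multiplier of $x$ were a root of unity, this minimum would be degenerate, because $Q_0$ divides $k$. Then $x$ would be a partially degenerate minimum, contrary to Theorem \ref{sdm}. So all iterates of $x$ are non-degenerate, and $\mu(x^k)=d+n-1$. By \eqref{index},
\[
0<\{k\theta_i\}<\eta\qquad\text{for }i=1,\dots,n-1.
\]

Fix one such pair $\eta,T$. Choose a very large $\eta''$-recurrent $T''$ with $\eta''<\min_i\{k\theta_i\}$. Then $T'=T''-T$ is $2\eta$-recurrent. If $k',d'$ are the corresponding integers for $x$, then $\{k'\theta_i\}>1-2\eta$ for all $i$. Therefore $\mu(x^{k'})=d'-n+1$.

By (S4) and parity, $s(t)=d'-n$ just below the action of $x^{k'}$. Between this point and $(T')^+$ there are at most $r$ actions, one for each prime orbit. By Lemma \ref{gap}, $s((T')^+)=d'_j+n$ for some $j$. By \eqref{jump}, $d'_j$ is within a bounded distance of $d'$, so $d'_j=d'$. Thus $s$ increases by $2n$ in at most $r$ steps, and \eqref{jump} gives $r\geq n$.\qed

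\begin{Remark}
Convexity was used only to approximate $\Sigma$. So Theorem \ref{ekeland} holds for every smooth star-shaped hypersurface which is a $C^\infty$-limit of non-degenerate dynamically convex ones.
\end{Remark}

\section{Applications}\label{appl}

We return to the Newtonian system $\ddot q=-\nabla U(q)$ with a smooth potential. Let a compact Lie group $\Gamma$ act orthogonally on $\R^n$ and preserve $U$. The theorem of \cite{PRS} assumes that $\dim\ker\nabla^2U(q_0)=\dim\Gamma(q_0)$. For minimal orbits we can say what happens when this fails.

\begin{Corollary}
Assume that the isotropy group of $q_0$ is trivial, that $U>U(q_0)$ at all nearby points outside $\Gamma(q_0)$, and that $\dim\ker\nabla^2U(q_0)>\dim\Gamma(q_0)$. Then there are solutions $q_k$ with zero momentum which converge uniformly to the orbit $\Gamma(q_0)$ and whose projections to $\R^n/\Gamma$ are non-constant and periodic, with minimal periods tending to infinity.
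\end{Corollary}

\begin{proof}
Near $\Gamma(q_0)$ the action is free, so the quotient map is a Riemannian submersion. The solutions with zero momentum are the horizontal lifts of the solutions of the Newtonian system on the quotient. The Hamiltonian of that system has a strict local minimum with degenerate Hessian, and Theorem \ref{main} applies.
\end{proof}

The next statement follows at once from Theorem \ref{ekeland}. The set of minima may be degenerate and need not be a single point.

\begin{Corollary}\label{convexU}
If $U$ is convex and $U(q)\to\infty$ as $|q|\to\infty$, then every energy level above $\min U$ carries at least $n$ geometrically distinct periodic orbits.
\end{Corollary}

\begin{Example}
The potential
\[
U(q)=\tfrac12(q_1-q_3^2)^2+2(q_2-q_1^2-q_1q_3)^2+q_3^4
\]
has a strict minimum at the origin, with Hessian $\operatorname{diag}(1,4,0)$. Its frequencies are in the resonance $1:2:0$. The theorems of \cite{Sz,DR} give small solutions with periods close to $\pi$ or $2\pi$. Theorem \ref{main} adds small solutions of arbitrarily large minimal period which oscillate along the $q_3$-axis. The same holds if $q_3^4$ is replaced by $\exp(-1/q_3^2)$.
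\end{Example}

\begin{Example}
Consider the Fermi--Pasta--Ulam chain with fixed ends,
\[
U(q)=\sum_{j=0}^nf(q_{j+1}-q_j),\qquad q_0=q_{n+1}=0,\qquad f(s)=\tfrac12s^2+\tfrac13s^3+\tfrac1{12}s^4.
\]
Here $f''(s)=(1+s)^2$. For $n\geq2$ the potential is convex and not even, and its Hessian is degenerate at some points of every sufficiently high energy level. By Corollary \ref{convexU}, the chain has at least $n$ periodic orbits of every positive energy.
\end{Example}

\end{document}
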